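\documentclass[reqno,a4paper,11pt]{amsart}
\numberwithin{equation}{section}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\PV}{p.v.}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Nonlocal minimal surfaces of Scherk and Schwarz type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $s\in(0,1)$ we construct smooth, properly embedded surfaces in $\R^3$ with zero fractional mean curvature of order $s$ which correspond to Scherk's singly and doubly periodic surfaces, to the Schwarz P surface, and to the Schwarz diamond family. The doubly periodic surface is unique and, among rectangles, it exists only over the square. Unlike in the classical case, the wings of the singly periodic surface are forced to be orthogonal.
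\end{abstract}

\maketitle

\section{Introduction}

Given $s\in(0,1)$, we look for periodic open sets $E\subseteq\R^3$, with boundary of class $C^\infty$, such that
\begin{equation}\label{prob}
\PV\int_{\R^3}\frac{\chi_E(q)-\chi_{\R^3\setminus E}(q)}{|q-p|^{3+s}}\,dq=0
\qquad\text{for every }p\in\partial E.
\end{equation}
Up to its sign, the integral is the \emph{fractional mean curvature} of $\partial E$ at $p$, that is, the first variation of the $s$-perimeter of Caffarelli, Roquejoffre, and Savin~\cite{CRS}. When \eqref{prob} holds we call $\partial E$ an \emph{$s$-minimal surface}. In this paper such a surface is therefore smooth and properly embedded, and need not be a minimizer. The classical minimal surface equation is recovered, after normalization, as $s\uparrow1$.

Few solutions of \eqref{prob} are available. D\'avila, del Pino, and Wei~\cite{DdPW} constructed a catenoid and a two-sheeted surface for $s$ close to $1$. For arbitrary $s$ one has, besides planes, the helicoid~\cite{CDdP} and the disconnected rotationally symmetric examples of~\cite{GNT}. In high dimension there are also non-flat entire graphs~\cite{dPW}. The min-max theory of~\cite{CFS} applies to flat tori, but it does not prescribe the topology of the surfaces it produces. Periodic surfaces of constant fractional mean curvature, modelled on cylinders and slabs, are studied in~\cite{CFSW,CCM,MNT}.

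In the classical theory, the catenoid and the helicoid were followed by the periodic surfaces of Scherk~\cite{Scherk} and Schwarz~\cite{Schwarz}. To our knowledge, their nonlocal counterparts were not known to exist for any $s$. The classical constructions do not carry over. No Weierstrass representation is available, and a piece of surface cannot be found first and reflected afterwards, because its reflected copies enter the equation it has to solve.

\subsection{Main results}

A \emph{half-turn} is a rotation by $\pi$ about a line. If $M$ is a surface whose boundary consists of lines, half-lines, or segments, its \emph{Schwarz continuation} is the union of the images of $\overline M$ under the group generated by the half-turns about them.

Let $Q_{a,b}:=(-\frac a2,\frac a2)\times(-\frac b2,\frac b2)$ and $Q:=Q_{\pi,\pi}$. A continuous $f:Q_{a,b}\to\R$ is a \emph{Scherk function} if it tends to $+\infty$ on the open sides $\{|x|=\frac a2\}$, it tends to $-\infty$ on the open sides $\{|y|=\frac b2\}$, and the Schwarz continuation of its graph is an $s$-minimal surface. Here the boundary of the graph consists of the vertical lines through the four corners. The classical model is $\log(\cos y/\cos x)$ on $Q$.

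\begin{theorem}[Doubly periodic surface]\label{thm:double}
For every $s\in(0,1)$ there exists a Scherk function on $Q$.
\end{theorem}

The next surface is modelled on $\{\sinh x\sinh y+\sin z=0\}$.

\begin{theorem}[Singly periodic surface]\label{thm:single}
For every $s\in(0,1)$ there exists a surface $M\subseteq(0,\infty)^2\times(-\pi,0)$, bounded by the four horizontal edges of this box, whose Schwarz continuation $\Sigma$ is an $s$-minimal surface. The surface $M$ is a graph over a strip in the direction $(1,1,0)$. The surface $\Sigma$ is $2\pi$-periodic in $z$, and
\begin{equation}\label{wings}
\min\{|x|,|y|\}\to0\qquad\text{as }x^2+y^2\to\infty,\quad(x,y,z)\in\Sigma.
\end{equation}
\end{theorem}

\begin{theorem}[Triply periodic surfaces]\label{thm:triple}
Let $s\in(0,1)$.
\begin{enumerate}[label=$\roman*)$,leftmargin=3em]
\item There exists an $s$-minimal surface which is invariant under the permutations of the coordinates and under the reflections in the planes $\{x=k\pi\}$, $k\in\Z$, and which divides $\R^3$ into two congruent regions. Its quotient in $\R^3/(2\pi\Z)^3$ is isotopic to $\{\cos x+\cos y+\cos z=0\}$. In particular, it is connected and has genus three.
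\item For every $h\in(0,\infty)$ there exists a continuous $f:Q\to(-h,h)$, tending to $h$ on the open sides $\{|x|=\frac\pi2\}$ and to $-h$ on the open sides $\{|y|=\frac\pi2\}$, such that the Schwarz continuation of its graph is a triply periodic $s$-minimal surface.
\end{enumerate}
\end{theorem}

The first surface corresponds to the Schwarz P surface. The graphs in $ii)$ span a skew octagon and correspond to the tetragonal diamond family. The contour of the Schwarz D surface is the one with $h=\pi/\sqrt8$.

The three theorems come from a single construction, carried out in Section~\ref{sec:ex}, which is not perturbative in $s$. We find stationary points of a threshold scheme, of the kind studied by Caffarelli and Souganidis~\cite{CS}, among functions that are monotone in each variable on a fundamental box. A suitable form of Schwarz reflection, described in Section~\ref{sec:refl}, makes this class invariant. The class also contains unwanted solutions, such as two orthogonal planes, and we exclude them with the barriers of Section~\ref{sec:bar}. The limit of the scheme is at first only a viscosity solution. In Section~\ref{sec:visc} we give a criterion under which such a solution minimizes the $s$-perimeter in small balls and is smooth.

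We turn to uniqueness and non-existence. For classical minimal graphs, the following statement is a case of the theorem of Jenkins and Serrin~\cite{JS}.

\begin{theorem}[Scherk functions on rectangles]\label{thm:rect}
Let $s\in(0,1)$. If $a\ne b$, there is no Scherk function on $Q_{a,b}$. If $a=b$, any two Scherk functions differ by a constant.
\end{theorem}

Classical singly periodic Scherk surfaces exist with any angle between their wings. This is false for \eqref{prob}.

\begin{proposition}[No oblique wings]\label{prop:angle}
Let $X_\vartheta$ be the union of two opposite wedges of opening $\vartheta\in(0,\pi)$ determined by two crossing planes. If $\partial E$ is an $s$-minimal surface and $E\triangle X_\vartheta$ lies within bounded distance of $\partial X_\vartheta$, then $\vartheta=\pi/2$.
\end{proposition}

These two results are proved in Section~\ref{sec:non-ex}.

\subsection{Notation}

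Points are written $p=(x,y,z)=(p_1,p_2,p_3)$. The relations $p\le q$ and $p<q$ are meant to hold in all three coordinates. A function is \emph{decreasing} if it is non-increasing in each variable, possibly after modification on a null set. We put
\[
u_E:=\chi_E-\chi_{\R^3\setminus E},\qquad K(p):=|p|^{-3-s},\qquad Au(p):=\PV\int_{\R^3}u(q)K(q-p)\,dq,
\]
so that \eqref{prob} reads $Au_E=0$ on $\partial E$. Balls are open. Positive constants $c,C$ depend only on $s$, unless a subscript indicates otherwise.

\section{Reflections and heat kernels}\label{sec:refl}

Let $\Gamma_t$ be the heat kernel of $\R^3$. For $\eps\ge0$ set
\begin{equation}\label{Keps}
K_\eps:=c_s\int_\eps^\infty\Gamma_t\,\frac{dt}{t^{1+s/2}},
\end{equation}
where $c_s$ is chosen so that $K_0=K$. For $\eps>0$ the kernel $K_\eps$ is radial and belongs to $W^{1,1}(\R^3)$, and it increases to $K$ as $\eps\downarrow0$. We write $A_\eps u:=K_\eps*u$ and $A_0:=A$.

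Suppose that $|u|\le1$, that $u=1$ a.e.\ in a ball $B$ of radius $r$, and that $p\in\partial B$. Then
\begin{equation}\label{touch}
Au(p)=\lim_{\eps\downarrow0}A_\eps u(p)=\int_{\R^3}(u-u_B)\,K(\cdot-p)-\omega r^{-s}\in(-\infty,+\infty],
\end{equation}
with $\omega=\omega(s)>0$. Indeed, let $H\supseteq B$ be the half-space tangent to $B$ at $p$. Since $u_H$ has zero mean on the spheres centred at $p$, we may replace $u$ by $u-u_H=(u-u_B)-2\chi_{H\setminus B}$. The first term is non-negative and the second is integrable against $K(\cdot-p)$. If $\partial E$ is smooth, then $u_E-u_H$ vanishes on two tangent balls of locally uniform radius, and so
\begin{equation}\label{unif}
A_\eps u_E\to Au_E\qquad\text{locally uniformly on }\partial E.
\end{equation}

A \emph{labelled box} is a product $\CC=I_1\times I_2\times I_3$ of open intervals, possibly unbounded, each of whose closed faces is declared \emph{positive}, \emph{negative}, or a \emph{mirror}. Positive and negative faces are called \emph{signed}, and $\CC^*$ denotes $\overline\CC$ minus the signed faces. An edge along which a positive face meets a negative one is a \emph{rib}.

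Let $G$ be the group generated by the reflections in the faces. The \emph{tiles} $g\CC$, $g\in G$, are disjoint and cover $\R^3$ up to a null set. Define homomorphisms $\sigma_\pm:G\to\{1,-1\}$ on the generators as follows: $\sigma_+=-1$ exactly for the negative faces, and $\sigma_-=-1$ exactly for the positive faces. For functions on $\CC$, put
\[
\EE_\pm w(gp):=\sigma_\pm(g)\,w(p)\quad(p\in\CC,\ g\in G),\qquad
\EE v:=\EE_+\frac{1+v}2-\EE_-\frac{1-v}2 .
\]
The function $u=\EE v$ extends $v$. If $\sigma_+(g)=\sigma_-(g)$, we call the tile $g\CC$ \emph{black}, and then $u\circ g=\sigma_+(g)u$ in $\R^3$. The remaining tiles are \emph{white}, and on them $u$ equals the constant $\sigma_+(g)$. Thus $u$ is even across mirrors, equals $1$ beyond a positive face, equals $-1$ beyond a negative face, and is odd under the half-turn about a rib. In particular, $Au=0$ on the ribs.

Let $\kappa_t^+$ be the heat kernel of $\CC$ with Dirichlet conditions on the negative faces and Neumann conditions on the others. Let $\kappa_t^-$ be the one with Dirichlet conditions on the positive faces instead.

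\begin{lemma}\label{lem:heat}
Let $v:\CC\to[-1,1]$ be measurable, $u=\EE v$, and $t>0$.
\begin{enumerate}[label=$\roman*)$,leftmargin=3em]
\item For $p\in\overline\CC$,
\begin{equation}\label{rep}
\Gamma_t*u(p)=\int_\CC\kappa_t^+(p,\cdot)\,\frac{1+v}2-\int_\CC\kappa_t^-(p,\cdot)\,\frac{1-v}2 .
\end{equation}
This quantity is non-decreasing in $v$. If $v$ is not constant, it is positive at points lying on a positive face and on no negative face, and negative in the opposite situation.
\item We have $u\,(\Gamma_t*u)\ge0$ in every white tile.
\item Assume that no face $\{p_i=\inf I_i\}$ is negative, that no face $\{p_i=\sup I_i\}$ is positive, and that $v$ is decreasing. Then $\Gamma_t*u$ is decreasing in $\overline\CC$. If $u$ is not independent of the variable $p_i$, then $\partial_i(\Gamma_t*u)(p)<0$ at all $p\in\CC^*$ with $p_i\in I_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Formula \eqref{rep} is the method of images. The function $\kappa^\pm_t(p,\cdot)$ vanishes if $p$ lies on one of its Dirichlet faces, and is positive in $\CC$ otherwise. This gives $i)$. At the point $gp$ the two integrals in \eqref{rep} are multiplied by $\sigma_+(g)$ and $\sigma_-(g)$ respectively, which gives $ii)$.

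For $iii)$, let $w=(1+v)/2\ge0$. The distribution $-\partial_i\EE_+w$ is a measure, non-negative in $\CC$. It gives no mass to the faces across which $\EE_+w$ is even. The only face orthogonal to $e_i$ across which $\EE_+w$ may be odd is $\{p_i=\sup I_i\}$. There the function jumps from $w$ to $-w$, so the measure is again non-negative. Differentiation reverses the parity across the faces orthogonal to $e_i$ and preserves it across the others. Hence $-\partial_i(\Gamma_t*\EE_+w)$ is, in $\overline\CC$, the integral of a non-negative measure against the kernel obtained from $\kappa^+_t$ by exchanging Dirichlet and Neumann conditions in the $i$-th variable. It is therefore non-negative, and it is positive at the stated points unless $\partial_i\EE_+w\equiv0$. The same reasoning applies to $\partial_i\EE_-\frac{1-v}2$, and the claim follows by adding the two terms.
\end{proof}

\section{Barriers}\label{sec:bar}

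The first barrier opens a neck along the line where two orthogonal planes cross. Its horizontal sections are crosses with a square added at the centre. Planar sets of this shape were used in~\cite{CDNV} to prove that the cross fattens under the fractional curvature flow.

\begin{lemma}\label{lem:horn}
There exists $\delta=\delta(s)\in(0,\frac1{10})$ with the following property. Let either $\rho(z)=-\delta\sin z$ and $z_0\in[-\frac\pi2,0)$, or $\rho(z)=-\delta\tanh z$ and $z_0<0$. Let $p=(x_0,\rho(z_0),z_0)$ with $|x_0|\le\rho(z_0)$, and let $d=\min\{|z_0|,1\}$. If $|u|\le1$ and
\begin{equation}\label{hornhyp}
u=1\quad\text{a.e.\ in }B_d(p)\cap\big\{|y|<\max\{|x|,\rho(z)\}\big\},
\end{equation}
then $Au(p)>0$.
\end{lemma}

\begin{proof}
Write $\rho_0=\rho(z_0)$. Then $0<\rho_0\le\delta d$ and $|\rho'|,|\rho''|\le\delta$. Consider
\begin{gather*}
X=\{|y|<|x|\},\qquad H=\{y<\rho_0+\rho'(z_0)(z-z_0)\},\\
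Y=\{(x-x_0)^2+(y-\rho_0)^2<x_0^2+\rho_0^2\},
\end{gather*}
and let $w=u_H$ in $Y$ and $w=u_X$ outside $Y$. The integral of $wK(\cdot-p)$ over any spherical shell centred at $p$ is zero. For the part in $Y$, this follows by reflecting through the point $p$. The rest of the shell is a union of horizontal circles centred on the axis of $Y$. On each of them $K(\cdot-p)$ is constant, and each of them encloses the $z$-axis. Two perpendicular chords crossing inside a circle cut it into four arcs, and two opposite arcs make up half of the circle. So $u_X$ has zero mean on these circles.

We now compare $u$ with $w$ in $B_d(p)$. Since $Y\subseteq\{xx_0+y\rho_0>0\}$, the cylinder $Y$ does not meet the wedge $\{y\le-|x|\}$. Outside $Y$ we have $u\ge w$, and $u-w=2$ on
\[
\big\{|x|<-y<\rho_0/2,\ |z-z_0|<\rho_0\big\}.
\]
This set has volume $\rho_0^3/2$ and lies in $B_{3\rho_0}(p)$. Inside $Y$ we have $u=1$ wherever $y<\rho(z)$. Hence $u<w$ only at points whose distance from $\partial H$ is at most $(z-z_0)^2$, and the integral of $K(\cdot-p)$ over these points of $B_1(p)$ is at most $C$. Taking into account the complement of $B_d(p)$, we get
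\[
Au(p)\ge c\rho_0^{-s}-C-Cd^{-s}\ge(c\delta^{-s}-C)\,d^{-s},
\]
which is positive if $\delta$ is small.
\end{proof}

The second barrier keeps the singly periodic surface from degenerating into horizontal planes.

\begin{lemma}\label{lem:outer}
There exists $L=L(s)\ge10$ with the following property. Let
\[
N:=\big\{(x,y,z):\dist\big((x,y),[2L,\infty)^2\big)<L\big\}.
\]
If $|u|\le1$ and $u=-1$ a.e.\ in $N\cup\{x>0,\,y>0,\,\sin z>0\}$, then $Au<0$ on $\partial N$.
\end{lemma}

\begin{proof}
Each $p\in\partial N$ lies on the boundary of a ball of radius $L$ contained in $N$, and the tangent plane at $p$ is vertical. As $p_1,p_2\ge10$, the set $B_5(p)\cap\{x>0,\,y>0,\,\sin z>0\}$ contains a unit ball on the other side of this plane. By \eqref{touch} applied to $-u$, we have $-Au(p)\ge c-\omega L^{-s}$.
\end{proof}

The last barrier is a periodic version of the cross with a square. It will identify the ends of the doubly periodic surface. Let $\langle x\rangle:=\dist(x,2\pi\Z)$.

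\begin{lemma}\label{lem:ends}
For $\lambda\in(0,\frac\pi2)$, let $m(a):=\min\{\max\{a,\lambda\},\pi-\lambda\}$ and
\[
w_\lambda(x,y,z):=\sgn\big(m(\langle x\rangle)-\langle y\rangle\big).
\]
Then $\Gamma_t*w_\lambda(0,\lambda,0)>0$ for every $t>0$.
\end{lemma}

\begin{proof}
Write $w(x,y)$ for $w_\lambda(x,y,z)$. Let $\theta$ be the heat kernel of $\R/2\pi\Z$ at time $t$, which is even, positive, and strictly decreasing on $[0,\pi]$. Then
\[
\Gamma_t*w_\lambda(0,\lambda,0)=2\iint_{\{0<a<b<\pi\}}\theta(a)\theta(b)\,W(a,b)\,da\,db,
\]
where $W(a,b)=w(a,b-\lambda)+w(a,b+\lambda)+w(b,a-\lambda)+w(b,a+\lambda)$. For $0<a<b<\pi$, the definition of $m$ gives:
\begin{itemize}
\item $w(b,a-\lambda)=1$;
\item $w(a,b-\lambda)=1$ if $b<a+\lambda$ or $b<2\lambda$;
\item $w(b,a+\lambda)=1$ if $b>a+\lambda$ and $a<\pi-2\lambda$.
\end{itemize}
Hence $W\ge0$ where $b<a+\lambda$. Almost everywhere in $T=\{a>0,\ a+\lambda<b<\pi\}$ we have
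\[
W\ge2n,\qquad n:=\chi_{\{b<2\lambda\}}-\chi_{\{a>\pi-2\lambda\}}.
\]
The reflection $(a,b)\mapsto(\pi-b,\pi-a)$ preserves $T$ and changes the sign of $n$. The set $T\cap\{n=1\}$ has positive measure. On it $a+b<\pi$, so that $\theta(a)\theta(b)>\theta(\pi-b)\theta(\pi-a)$. Therefore $\iint_T\theta(a)\theta(b)\,n>0$.
\end{proof}

\section{Viscosity solutions and their regularity}\label{sec:visc}

Let $u$ be measurable with $|u|=1$ a.e.\ in $\R^3$. We denote by $E^\pm$ the largest open set in which $u=\pm1$ a.e., and we put $\Sigma:=\R^3\setminus(E^+\cup E^-)$. We call $u$ a \emph{viscosity solution} if $|\Sigma|=0$ and, for either choice of sign,
\begin{equation}\label{visc}
\pm Au(p)\le0\quad\text{whenever $p\in\Sigma$ lies on the boundary of a ball contained in $E^\pm$.}
\end{equation}
Since $|\Sigma|=0$, an open set that does not meet $E^\pm$ is contained in $E^\mp$. A point of $\Sigma$ is \emph{regular} if, near it, $\Sigma$ is a $C^\infty$ surface with $E^+$ on one side and $E^-$ on the other. At regular points \eqref{visc} gives $Au=0$.

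We start with a stability property in the spirit of~\cite{BS}.

\begin{lemma}\label{lem:stab}
Let $|u_j|=1$ a.e., $u_j\to u$ in $L^1_{\rm loc}(\R^3)$, and $0\le\eps_j\to0$. Set $Z_j:=\supp(1-u_j)$. Let $B$ be a ball and $p\in\partial B$. Assume that $\dist(p,Z_j)\to0$, that every compact subset of $B$ is disjoint from $Z_j$ for large $j$, and that $A_{\eps_j}u_j\le0$ on $\partial Z_j$ in a fixed neighbourhood of $p$. Then $Au(p)\le0$.
\end{lemma}

\begin{proof}
Take a smaller ball $B_r(q)\subseteq B$ tangent at $p$. Let $p^j\in\partial Z_j$ be a point of $Z_j$ closest to $q$, and let $r_j=|p^j-q|$. Every limit point of $(p^j)$ lies in $\overline{B_r(q)}\setminus B=\{p\}$, so $p^j\to p$ and $r_j\to r$. Arguing as for \eqref{touch},
\[
0\ge A_{\eps_j}u_j(p^j)\ge\int_{\R^3}\big(u_j-u_{B_{r_j}(q)}\big)K_{\eps_j}(\cdot-p^j)-\omega r_j^{-s}.
\]
The integrand is non-negative, and we conclude by Fatou's lemma and \eqref{touch}.
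\end{proof}

Next we show that neither phase of a solution can be very thin.

\begin{lemma}\label{lem:thin}
There exists $\eta=\eta(s)\in(0,\frac1{10})$ such that, if $u$ is a viscosity solution and $B_r\cap\{|x|>\eta r\}\subseteq E^-$ for some $r>0$, then $0\in E^-$.
\end{lemma}

\begin{proof}
By scaling, let $r=1$, and suppose that $0\notin E^-$. The largest ball centred at $e_1/4$ and contained in $E^-$ has radius in $[\frac18,\frac14]$, and so it lies in $\{x>0\}$. It touches $\Sigma$ at a point $p$ with $|p|\le\frac12$ and $|p_1|\le\eta$. The ball $B_\eta(p-3\eta e_1)$ is contained in $E^-\cap\{x<0\}$. By \eqref{visc} and \eqref{touch}, we get $0\ge-Au(p)\ge c\eta^{-s}-C$, which is false for small $\eta$.
\end{proof}

We shall use the following known facts on minimizers of the $s$-perimeter. Boundaries are understood in the measure-theoretic sense.
\begin{enumerate}[label=(F\arabic*),leftmargin=3.5em]
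\item In a ball there is a minimizer for any exterior datum \cite[Theorem~3.2]{CRS}.
\item Suppose that $F$ has an exterior tangent ball at $p\in\partial F$, and that its $s$-perimeter cannot be decreased by removing subsets of a neighbourhood of $p$. Then $Au_F(p)\ge0$ \cite[Theorem~5.1]{CRS}.
\item If $F$ is a minimizer near $0\in\partial F$, a sequence of its blow-ups converges in $L^1_{\rm loc}$ to a set that is a minimizer in every ball. If this set is a half-space, then $\partial F$ is $C^{1,\gamma}$ near $0$ \cite[Theorem~3.3, Corollary~4.4, Theorem~6.1]{CRS}, and hence $C^\infty$ \cite{BFV,FV}.
\item If the subgraph of a locally bounded function on $\R^2$ is a minimizer in every ball, then the function is smooth \cite[Theorem~1.2]{CC} and affine \cite{FV}.
\end{enumerate}

A leaf of a foliation by solutions is a minimizer; see~\cite{Cabre} for nonlocal perimeters. The translates of our surfaces are ordered only locally, so we need a localized form of this principle. To compare two non-smooth sets we thicken one of them, as in \cite[Section~5]{CRS} and~\cite{DSV}.

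\begin{proposition}\label{prop:reg}
Let $u$ be a viscosity solution and $\bar p\in\Sigma$. Assume that there are a ball $V$ centred at $\bar p$ and a vector $e\ne0$ such that:
\begin{enumerate}[label={\rm(R\arabic*)},leftmargin=3.5em]
\item $u$ is non-increasing in the direction $e$ in $V$, and $\Sigma\cap V$ contains no segment parallel to $e$;
\item there is an open cone $\Lambda\ni e$ with $V\cap(\bar p-\Lambda)\subseteq E^+$ and $V\cap(\bar p+\Lambda)\subseteq E^-$.
\end{enumerate}
Then $\bar p$ is regular.
\end{proposition}

\begin{proof}
Choose coordinates in which $\bar p=0$ and $e$ points along $e_3$. Write $p=(p',p_3)$ and $E=E^+$. By (R1) and (R2), each vertical line close to $0$ meets $\Sigma\cap V$ exactly once, with $E^+$ below and $E^-$ above. As $E^\pm$ are open, there are $R>0$, $M\ge1$, and a continuous $f$ with $|f(p')|\le M|p'|$ such that
\[
E^\pm\cap B_{4R}=\{\mp\ell>0\}\cap B_{4R},\qquad\ell(p):=p_3-f(p').
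\]
Let $r\le R/(10M)$, and let $F$ be a minimizer in $B_r$ with $F\setminus B_r=E\setminus B_r$. We claim that $F=E$ a.e.\ if $r$ is small.

Set $Z=\overline{B_{2R}}\cap\supp\chi_F$ and suppose that $t_0:=\max_Z\ell>0$. Fix $\tau\in(0,\min\{t_0,r\})$ such that $|\ell(a+\mu)-\ell(a)|<t_0/2$ for $|a|\le2R$ and $|\mu|\le\tau$. Let
\[
t:=\max\big\{\ell(p+\mu):p\in Z,\ |\mu|\le\tau\big\}\ge t_0,
\]
and from now on let $(p,\mu)$ be a maximum point. Then $\ell(p)>0$, which forces $|p|\le r$ and thus $t\le4Mr$. Put $w=te_3-\mu$, so that $|w|\le2t$.

The open ball $B_\tau(p-te_3)$ lies in $\{\ell\le0\}$, and hence in $E$. The point $p-w$ belongs to $\Sigma$ and to the closure of this ball. Therefore $|\mu|=\tau$, and \eqref{visc} gives $Au_{E+w}(p)\le0$. By the maximality of $t$, the ball $B_\tau(p+\mu)$ does not meet $Z$, so it is an exterior tangent ball to $F$ at $p$. Moreover $p\in E^-$, so near $p$ the set $F$ is contained in $B_r$. Thus (F2) applies and $Au_F(p)\ge0$. Both values are finite by \eqref{touch}, and we obtain
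\begin{equation}\label{diff}
\PV\int_{\R^3}(\chi_{E+w}-\chi_F)\,K(\cdot-p)\le0.
\end{equation}

Take $\zeta\in C_c^\infty(B_{2R};[0,1])$ with $\zeta=1$ in $B_R$ and $|\nabla\zeta|\le2/R$. For $a\in Z$ we have $\ell(a-w)=\ell(a+\mu)-t\le0$. Hence $\chi_{E+w}\ge\chi_F$ a.e.\ in $B_{2R}$. By the choice of $\tau$, the set
\[
\big\{a:r<|a'|<2r,\ 0<\ell(a)<t/2\big\}
\]
is contained in $(E+w)\setminus F$. It has volume $\frac32\pi r^2t$ and lies in $B_{6Mr}$. Consequently
\[
\int_{\R^3}(\chi_{E+w}-\chi_F)\,\zeta\,K(\cdot-p)\ge c_M\,t\,r^{-1-s}.
\]
On the other hand, $F=E$ on the support of $k:=(1-\zeta)K(\cdot-p)$, and so
\[
\Big|\int_{\R^3}(\chi_{E+w}-\chi_F)\,k\Big|\le|w|\,\|\nabla k\|_{L^1(\R^3)}\le C\,t\,R^{-1-s}.
\]
These two estimates contradict \eqref{diff} if $r/R$ is small in terms of $s$ and $M$. Hence $F\subseteq E$ a.e. The same argument for the complements gives the opposite inclusion, and the claim follows.

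So $E$ is a minimizer in $B_r$. Let $E_0$ be a blow-up limit as in (F3). Its characteristic function is non-increasing in $p_3$, and $\{p_3<-M|p'|\}\subseteq E_0\subseteq\{p_3\le M|p'|\}$ up to null sets. Thus $E_0$ is the subgraph of a locally bounded function. By (F4) it is a half-space, and (F3) completes the proof.
\end{proof}

\section{Existence. Proofs of Theorems~\ref{thm:double}, \ref{thm:single}, and~\ref{thm:triple}}\label{sec:ex}

The proof has five steps, one for each subsection.
\begin{enumerate}[label=Step \arabic*),leftmargin=5em]
\item We attach to each surface a labelled box and two obstacles.
\item We solve an obstacle problem for the regularized operator $A_\eps$.
\item We let $\eps\downarrow0$. The barriers show that the limit is a viscosity solution.
\item We check the hypotheses of Proposition~\ref{prop:reg} at every point.
\item We determine the shape of the resulting surfaces.
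\end{enumerate}

\subsection{Boxes and obstacles}

Let $\delta$ and $N$ be as in Lemmas~\ref{lem:horn} and~\ref{lem:outer}, and let $S(x,y,z):=(-y,-x,-z)$. We consider three cases. In each of them the \emph{obstacles} $O^\pm$ are subsets of $\CC$, and $J^\pm$ are closed subsets of $\overline\CC$.

\smallskip
\emph{Case} A (Theorem~\ref{thm:single}). Here $\CC=(0,\infty)^2\times(-\frac\pi2,0)$. The faces $\{x=0\}$ and $\{y=0\}$ are positive, $\{z=0\}$ is negative, and $\{z=-\frac\pi2\}$ is a mirror. A function on $\CC$ is \emph{admissible} if it is decreasing. We set
\[
O^+=\{x+y<-\sqrt2\,\delta\sin z\},\qquad O^-=N\cap\CC,\qquad J^\pm=\overline{O^\pm}.
\]

\emph{Case} D$_h$, with $h\in(0,\infty]$ (Theorems~\ref{thm:double} and~\ref{thm:triple}.$ii$). Here $\CC=(-\frac\pi2,0)\times(0,\frac\pi2)\times(-h,h)$. The face $\{x=-\frac\pi2\}$ is positive, $\{y=\frac\pi2\}$ is negative, and $\{x=0\}$, $\{y=0\}$ are mirrors. If $h<\infty$, the face $\{z=-h\}$ is positive and $\{z=h\}$ is negative. A function $v$ is admissible if it is decreasing and $v\circ S=-v$. We set
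\[
O^+=\{y<-\delta\tanh z\},\qquad J^+=\overline{O^+\cap\{x+y>0\}},\qquad O^-=S(O^+),\qquad J^-=S(J^+).
\]

\emph{Case} P (Theorem~\ref{thm:triple}.$i$). Here $\CC=(-\pi,0)\times(0,\pi)\times(-\frac\pi2,\frac\pi2)$ and all faces are mirrors. In the coordinates $\xi=(x+\pi,y,z+\frac\pi2)$ the box is $(0,\pi)^3$, and $S$ becomes $\xi\mapsto(\pi-\xi_2,\pi-\xi_1,\pi-\xi_3)$. A function $v$ is admissible if it is decreasing, it is invariant under the permutations of $\xi_1,\xi_2,\xi_3$, and $v\circ S=-v$. We let $O^+$ and $J^+$ be the unions of the images, under these permutations, of
\[
\{y<-\delta\sin z\}=\{\xi_2<\delta\cos\xi_3\}\qquad\text{and}\qquad\overline{\{-x<y<-\delta\sin z\}},
\]
respectively. Again $O^-=S(O^+)$ and $J^-=S(J^+)$.

\smallskip
The origin, together with its images under the permutations in case P, is called a \emph{tip}. In all cases $O^+\cap O^-=\varnothing$, and $J^+\cap J^-$ contains only tips. In case P this holds because points of $O^+$ have two coordinates $\xi_i$ below $\frac\pi2$, while points of $O^-$ have two above $\frac\pi2$. The functions $\chi_{O^+}$ and $-\chi_{O^-}$ are decreasing. Hence, if $v:\CC\to[-1,1]$ is admissible, so is the function $\Pi v$ which equals $\pm1$ on $O^\pm$ and $v$ elsewhere.

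In cases D$_h$ and P we have $p\le S(p)$ when $x+y\le0$ and $z\le0$. So every admissible $v$ satisfies
\begin{equation}\label{sign}
v\ge0\quad\text{in }\CC\cap\{x+y\le0,\ z\le0\}\qquad\text{(cases D$_h$ and P).}
\end{equation}
It follows that, in all three cases,
\begin{equation}\label{active}
O^\pm\cap\{\pm U<0\}\subseteq J^\pm\qquad\text{for every continuous admissible }U.
\end{equation}

Let $v:\CC\to[-1,1]$ be admissible and $u=\EE v$. In cases D$_h$ and P the map $S$ preserves $\CC$ and exchanges positive and negative faces, so the symmetries of $v$ extend to $u$. In all cases, then, each tip is fixed by an isometry under which $u$ is odd, and $Au$ vanishes there. By Lemma~\ref{lem:heat}, the restriction of $A_\eps u$ to $\CC$ is admissible.

Suppose in addition that $v=\pm1$ on $O^\pm$. Then $u$ is independent of none of the variables. Indeed, if $u$ were independent of $p_i$ and some face orthogonal to $e_i$ were signed, then $v$ would be constant. In cases D$_\infty$ and P, the vertical lines near the $z$-axis meet both obstacles, so $u$ depends on $z$. In case P the other variables follow by permutation. Lemma~\ref{lem:heat}.$iii$ and \eqref{Keps} now give, for $\eps\in(0,1]$,
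\begin{equation}\label{strict}
A_\eps u(p)-A_\eps u(q)\ge A_1u(p)-A_1u(q)>0\qquad\text{if }p,q\in\CC^*,\ p\le q,\ p\ne q.
\end{equation}

\subsection{The regularized problems}

Fix $\eps\in(0,1]$. The admissible functions $U$ with $\|U\|_{L^\infty}\le\|K_\eps\|_{L^1}$ and $\|\nabla U\|_{L^\infty}\le\|\nabla K_\eps\|_{L^1}$ form a non-empty convex set, which is compact for locally uniform convergence. For each $k\ge1$, the map
\[
U\longmapsto\big(A_\eps\,\EE\,\Pi\tanh(kU)\big)\big|_\CC
\]
sends this set continuously into itself. By the Schauder--Tychonoff theorem it has a fixed point $U_k$.

Uniformly bounded decreasing functions are bounded in $BV_{\rm loc}(\CC)$. So, along a subsequence, $\Pi\tanh(kU_k)$ converges a.e.\ to an admissible $v_\eps$, and $U_k\to U_\eps:=A_\eps\EE v_\eps$ pointwise in $\CC$. By \eqref{strict}, the set $\CC\cap\{U_\eps=0\}$ is null. Therefore
\begin{equation}\label{fixed}
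v_\eps=\Pi\sgn U_\eps\quad\text{and}\quad|v_\eps|=1\qquad\text{a.e.\ in }\CC.
\end{equation}
We use the first identity to define $v_\eps$ at every point of $\CC$.

\subsection{The limit as $\eps\downarrow0$}

Choose $\eps_j\downarrow0$ such that $v_j:=v_{\eps_j}$ converges a.e.\ to some $v$. Then $v$ is admissible, $|v|=1$ a.e., and $v=\pm1$ on $O^\pm$. Put $u_j=\EE v_j$ and $u=\EE v$. We show that $u$ is a viscosity solution.

Let $\Omega^\pm$ be the open set of points having a neighbourhood in which $u_j=\pm1$ a.e.\ for all large $j$. Given $p<p'$ in $\CC$, we can pick $q$ with $p<q<p'$ such that $v_j(q)$ is eventually equal to $1$ or eventually equal to $-1$. By monotonicity,
\begin{equation}\label{octant}
p\in\Omega^+\quad\text{or}\quad p'\in\Omega^-\qquad\text{whenever }p,p'\in\CC,\ p<p'.
\end{equation}
So the closed set $\Sigma':=\R^3\setminus(\Omega^+\cup\Omega^-)$ meets each line parallel to $(1,1,1)$ at most once within $\CC$. Moreover, $\Sigma'$ is contained in the union of the closed black tiles, since all the tiles around any other point are white and of the same sign. Hence $|\Sigma'|=0$.

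We claim that
\begin{equation}\label{previsc}
\pm Au(p)\le0\quad\text{if }p\in\overline\CC\setminus(J^\mp\cup\Omega^\pm)\text{ lies on the boundary of a ball contained in }\Omega^\pm.
\end{equation}
Consider the upper sign, the other being analogous. If $p$ is on a rib, then $Au(p)=0$. Otherwise, every black tile adjacent to $p$ has the form $g\CC$ with $gp=p$ and $u_j\circ g=u_j$. We use \eqref{fixed} and \eqref{active} in these tiles, and Lemma~\ref{lem:heat}.$ii$ in the white ones. They show that $u_j=1$ a.e.\ on $\{A_{\eps_j}u_j>0\}$, in a neighbourhood of $p$ independent of $j$. Thus $A_{\eps_j}u_j\le0$ on $Z_j=\supp(1-u_j)$ in that neighbourhood. As $p\notin\Omega^+$, we have $\dist(p,Z_j)\to0$ along a subsequence, and Lemma~\ref{lem:stab} gives \eqref{previsc}.

Next we prove that
\begin{equation}\label{inactive}
\text{every point of $J^\pm$ other than a tip belongs to $\Omega^\pm$.}
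\end{equation}
Let $p=(x_0,y_0,z_0)\in J^+$ not be a tip. After a permutation in case P, or a rotation by $\pi/4$ about the $z$-axis in case A, we have $z_0<0$ and $|x_0|\le y_0\le\rho(z_0)$, with $\rho$ as in Lemma~\ref{lem:horn}. Let $d=\min\{|z_0|,1\}$. The ball $B_d(p)$ lies in $\{|x|,|y|<\frac\pi2,\ 2z_0<z<0\}$, and every $u_j$ satisfies \eqref{hornhyp}. Indeed, the set $\{|y|<\rho(z)\}$ is covered there by copies of $O^+$ and by white tiles on which $u_j=1$. The set $\{|y|<|x|\}$ is covered by such white tiles in case A, and by such white tiles and the mirror images of the region in \eqref{sign} in the other cases.

If $y_0<\rho(z_0)$, it follows that $p\in\Omega^+$. If $y_0=\rho(z_0)$, then $p$ lies on the boundary of a ball contained in $\Omega^+$, and $Au(p)>0$ by Lemma~\ref{lem:horn}. Since $p\notin J^-$, \eqref{previsc} forces $p\in\Omega^+$. This proves \eqref{inactive} for $J^+$. For $J^-$ it follows by symmetry in cases D$_h$ and P. In case A we have $u_j=-1$ a.e.\ in $N\cup\{x>0,\,y>0,\,\sin z>0\}$, and we argue in the same way with Lemma~\ref{lem:outer}.

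Recall that $Au=0$ at the tips. By \eqref{previsc}, \eqref{inactive}, and symmetry, \eqref{visc} holds with $\Omega^\pm$ and $\Sigma'$ in place of $E^\pm$ and $\Sigma$. Finally, $\Omega^\pm=E^\pm$. Indeed, $\Omega^+$ is a dense open subset of $E^+$. If it were a proper subset, some ball contained in $\Omega^+$ would touch $\Sigma'$ at a point of $E^+$. At that point $Au=+\infty$, a contradiction. The same holds for $\Omega^-$. Hence $u$ is a viscosity solution.

\subsection{Smoothness}

We first locate $\Sigma$ on the boundary of the box. We have
\begin{equation}\label{walls}
\text{positive faces minus ribs}\subseteq E^+,\qquad\text{negative faces minus ribs}\subseteq E^-.
\end{equation}
To see this, let $p$ lie on exactly one signed face, say a positive one. Then $E^+$ contains a half-ball centred at $p$, and $Au(p)>0$ by Lemma~\ref{lem:heat}.$i$ and \eqref{touch}. So $p\in E^+$ by \eqref{visc}. Two positive faces meet only along the $z$-axis in case A, where \eqref{inactive} applies, and along $\{x=-\frac\pi2,\,z=-h\}$ in case D$_h$. Near the points of this edge with $y<\frac\pi2$ we have $v=1$ by \eqref{sign}, and hence $u=1$. Two negative faces meet only in case D$_h$, along the image of this edge under $S$. This proves \eqref{walls}.

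A point of $\CC^*$ that lies on two or more mirrors and is not a tip has a neighbourhood whose intersection with $\CC$ is contained in one obstacle. So it is not in $\Sigma$.

Moreover, \eqref{strict} and \eqref{touch} imply that
\begin{equation}\label{noorder}
\text{there are no two distinct regular points $p\le q$ in $\CC^*$.}
\end{equation}

By symmetry it suffices to show that every $\bar p\in\Sigma\cap\overline\CC$ is regular. Five possibilities remain. We treat them in order, using Proposition~\ref{prop:reg} in each.

\smallskip
\emph{(a) $\bar p\in\CC$.} Conditions (R1) and (R2) hold with $e=(1,1,1)$, by \eqref{octant}.

\smallskip
\emph{(b) $\bar p$ lies on exactly one face, which is a mirror.} Translate and relabel the axes so that $\bar p=0$ and the mirror is $\{x=0\}$. If necessary, replace $u(p)$ by $-u(-p)$. Then, in a cube centred at $0$, the function $u$ is even in $x$ and non-increasing in $|x|$, $y$, and $z$. We work in this cube and take $e=(0,1,1)$.

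If $(0,y_0,z_0)\notin E^+$, monotonicity shows that the open set $\{y>y_0,\,z>z_0\}$ does not meet $E^+$, so it lies in $E^-$. This provides the cone in $E^-$ required by (R2). It also excludes segments of $\Sigma$ parallel to $e$ in the mirror. Off the mirror, such segments are excluded by (a) and \eqref{noorder}. Thus (R1) holds.

For small $r>0$ we have $(\eta r,-r,-r)\notin E^-$. Otherwise $E^-$ would contain $B_r\cap\{|x|>\eta r\}$ by monotonicity, and Lemma~\ref{lem:thin} would give $0\in E^-$. Hence the open set $\{|x|<\eta r,\,y<-r,\,z<-r\}$ does not meet $E^-$, and so it lies in $E^+$. The union of these sets over $r$ contains, near $0$, a cone around $-e$. Thus (R2) holds.

\smallskip
\emph{(c) $\bar p$ is a tip, in case {\rm D}$_h$ or {\rm P}.} We may assume $\bar p=0$, and we take $e=e_3$. Near $0$ the function $u$ is non-increasing in $z$, and all other points of $\Sigma$ are regular by (a) and (b). So \eqref{noorder} gives (R1). Near $0$ the obstacles give $\{|y|<\rho(z)\}\subseteq E^+$ and $\{|x|<\rho(-z)\}\subseteq E^-$, whence (R2).

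\smallskip
At this stage all points of $\Sigma\cap\CC^*$ are known to be regular.

\smallskip
\emph{(d) $\bar p$ lies on a rib and on no third signed face.} Let the rib be orthogonal to $e_i$ and $e_k$, and take $e=e_i+e_k$. Near $\bar p$ there are four quadrants around the rib. We have $u=1$ in the one containing the direction $-e$, and $u=-1$ in the one containing $e$. This is (R2). The other two quadrants are exchanged by the half-turn, and in both of them $u$ is non-increasing in $p_i$ and $p_k$. Hence $u$ is non-increasing in the direction $e$ near $\bar p$. By \eqref{walls}, a segment of $\Sigma$ parallel to $e$ would have a subsegment that is mapped into $\CC^*$ by a symmetry fixing $\bar p$. The image is again parallel to $e$, against \eqref{noorder}. This is (R1).

\smallskip
\emph{(e) $\bar p$ lies on three signed faces.} Up to the symmetry $S$, either $\bar p=0$ in case A, or $\bar p=(-\frac\pi2,\frac\pi2,-h)$ in case D$_h$. Two of the faces are positive. Let $e$ be the outer normal to the negative one, so that $e=e_3$ and $e=e_2$ respectively. Along almost every line parallel to $e$ near $\bar p$, either $u$ is non-increasing up to the plane of the negative face and equals $-1$ afterwards, or it equals $1$ up to that plane and is non-increasing afterwards. Segments are excluded as in (d), so (R1) holds.

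Near $\bar p$, we have $v=1$ in the intersection of $\CC$ with a circular cone around $-e$. This follows from the definition of $O^+$ in case A, and from \eqref{sign} in case D$_h$. Of the other three tiles meeting this cone, two are white with $u=1$ and one carries an even copy of $v$. So the cone lies in $E^+$. The half-turn about a rib through $\bar p$ maps it to the opposite cone, which therefore lies in $E^-$. This is (R2).

\smallskip
We conclude that $\Sigma=\partial E^+$ is an $s$-minimal surface.

\subsection{The shape of the surfaces}

In cases A and D$_h$, let $\widehat\CC$ be the box obtained by doubling $\CC$ across its mirrors, namely $(0,\infty)^2\times(-\pi,0)$ and $Q\times(-h,h)$. All its faces are signed. Set $M:=\Sigma\cap\widehat\CC$. By \eqref{walls}, both $\overline M\setminus M$ and $\Sigma\cap\partial\widehat\CC$ coincide with the union of the ribs of $\widehat\CC$. The black copies of $\widehat\CC$ are those obtained by an even number of reflections. Any two faces of $\widehat\CC$ are joined by a chain of faces in which consecutive ones share a rib, so these copies are the images of $\widehat\CC$ under the group generated by the half-turns about the ribs. Hence $\Sigma$ is the Schwarz continuation of $M$.

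\begin{proof}[Proof of Theorem~\ref{thm:single}]
We are in case A. A line with direction $(1,1,0)$ that meets $\widehat\CC$ enters it at a point of $E^+$, by \eqref{walls}, and eventually lies in $N\subseteq E^-$. By \eqref{noorder} it meets $M$ exactly once. So $M$ is a graph over a strip.

To prove \eqref{wings}, let
\[
\lambda:=\inf\big\{y>0:(x,y,-\tfrac\pi2)\in E^-\text{ for some }x>0\big\}\le L,
\]
and suppose that $\lambda>0$. By monotonicity, the translates $u(\cdot+je_1)$ converge a.e.\ to a function $u_\infty$, and each compact subset of $\{y>\lambda\}$ lies in $E^--je_1$ for large $j$. The point $p=(0,\lambda,-\frac\pi2)$ lies in none of the sets $E^--je_1$, $j\ge1$. Lemma~\ref{lem:stab}, applied to $-u(\cdot+je_1)$ with $\eps_j=0$, gives $Au_\infty(p)\ge0$. However, $u_\infty=-1$ both in the half-space $\{y>\lambda\}$ and in $\{0<y<\lambda,\,\sin z>0\}$, so that $Au_\infty(p)<0$. Hence $\lambda=0$. The same holds with $x$ and $y$ exchanged, and \eqref{wings} follows by monotonicity and symmetry.
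\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:double}]
We are in case D$_\infty$. Let
\[
\lambda:=\sup\big\{y\in[0,\tfrac\pi2):(0,y,z)\in E^+\text{ for some }z\big\}\ge\delta,
\]
and suppose that $\lambda<\frac\pi2$. The translates $u(\cdot-je_3)$ converge a.e.\ to a function $u_\infty=\EE v_\infty$. Each compact subset of $(Q\times\R)\cap\{|y|<\lambda\}$ lies in $E^++je_3$ for large $j$, while $p=(0,\lambda,0)$ lies in none of these sets. Lemma~\ref{lem:stab} gives $Au_\infty(p)\le0$.

On the other hand, the function $w_\lambda$ of Lemma~\ref{lem:ends} satisfies $w_\lambda=\EE(w_\lambda|_\CC)$, and in $\CC$ it is positive only on $\{y<\max\{-x,\lambda\}\}$. On this set $v_\infty=1$, by \eqref{sign} and the definition of $\lambda$. By Lemmas~\ref{lem:heat}.$i$ and~\ref{lem:ends},
\[
\Gamma_t*u_\infty(p)\ge\Gamma_t*w_\lambda(p)>0\qquad\text{for all }t>0.
\]
Thus $Au_\infty(p)>0$, a contradiction.

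So $\lambda=\frac\pi2$. By monotonicity, each vertical line over $Q$ lies in $E^+$ for $z$ near $-\infty$. By the symmetry $S$, it lies in $E^-$ for $z$ near $+\infty$. By \eqref{noorder} it meets $\Sigma$ at a single height $f(x,y)$. Since $E^\pm$ are open, $f$ is continuous, and \eqref{walls} gives its boundary values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
For $ii)$ we are in case D$_h$ with $h<\infty$. By \eqref{walls} we have $Q\times\{\mp h\}\subseteq E^\pm$, and we obtain $f$ as in the previous proof. The function $u$ has periods $2\pi e_1$, $2\pi e_2$, and $8he_3$.

For $i)$ we are in case P, and we use the coordinates $\xi$ on the torus $\R^3/(2\pi\Z)^3$. The symmetries hold by construction, and $S(E^+)=E^-$. Let $\phi_0=\cos\xi_1+\cos\xi_2+\cos\xi_3$ and $\phi_1=\Gamma_t*u$. Since $\Sigma$ is smooth and compact in the torus, for small $t$ the set $\{\phi_1=0\}$ is a normal graph over $\Sigma$, and hence isotopic to it. Because of the obstacles, for small $t$ the functions $\phi_0$ and $\phi_1$ have the same sign at the eight vertices $\{0,\pi\}^3$. By Lemma~\ref{lem:heat}.$iii$, both satisfy $\partial_i\phi<0$ when $\xi_i\in(0,\pi)$. So their convex combinations have no critical points except the vertices, and $0$ is a regular value of each of them. Therefore $\Sigma$ is isotopic to $\{\phi_0=0\}$. The Morse function $\phi_0$ has, in $\{\phi_0<0\}$, one minimum and three critical points of index one. So $\{\phi_0=0\}$ bounds a handlebody of genus three.
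\end{proof}

\section{Uniqueness and non-existence. Proofs of Theorem~\ref{thm:rect} and Proposition~\ref{prop:angle}}\label{sec:non-ex}

The first proof is a nonlocal version of the flux argument of~\cite{JS}.

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Write $D=Q_{a,b}$, and let $f$ be a Scherk function on $D$, with associated surface $\partial E$. Label the box $D\times\R$ by declaring the faces $\{|x|=\frac a2\}$ positive and the faces $\{|y|=\frac b2\}$ negative. Let $u=\EE\sgn(f-z)$. Both $u$ and $u_E$ are locally constant off $\partial E$ and change sign across the copies of the graph. The complement of the vertical lines through the corners of the tiles is connected, so $u=u_E$ or $u=-u_E$.

The kernels $\kappa_t^\pm$ are products of heat kernels $k_t^\pm$ of $D$ and of the heat kernel $\gamma_t$ of $\R$. Let $\beta_a=\chi_{\{\cos(\pi x/a)<0\}}$ and $\beta_b'=\chi_{\{\cos(\pi y/b)<0\}}$, so that $\EE_-1=1-2\beta_a$ and $\EE_+1=1-2\beta_b'$. For $p\in D$, formula \eqref{rep} gives
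\begin{equation}\label{flux}
A_\eps u\big(p,f(p)\big)=\int_D\Phi_\eps\big(p,q,f(q)-f(p)\big)\,dq+A_\eps\beta_a(p)-A_\eps\beta_b'(p),
\end{equation}
where the last two terms do not depend on the height, and
\[
\Phi_\eps(p,q,\tau):=c_s\int_\eps^\infty(k_t^++k_t^-)(p,q)\Big(\int_0^\tau\gamma_t\Big)\frac{dt}{t^{1+s/2}}.
\]
The function $\Phi_\eps$ is symmetric in $(p,q)$, and it is odd and strictly increasing in $\tau$. The images $gq$ of $q$ satisfy $|p-gq|\ge|p-q|$, and so
\[
|\Phi_\eps(p,q,\tau)|\le C\sum_{g\in G}|p-gq|^{-2-s}\le C_{a,b}\,|p-q|^{-2-s}.
\]
For $D_k=(1-\frac1k)D$, $k\ge2$, it follows that
\begin{equation}\label{layer}
\int_{D_k}\int_{D\setminus D_k}\sup_\tau|\Phi_\eps|\,dq\,dp\le C_{a,b}\int_{D\setminus D_k}\dist(q,D_k)^{-s}\,dq\le C_{a,b}\,k^{s-1}.
\end{equation}
By \eqref{unif}, the left-hand side of \eqref{flux} tends to zero uniformly on $D_k$ as $\eps\downarrow0$.

Integrate \eqref{flux} over $D_k$. The contribution of $D_k\times D_k$ vanishes by antisymmetry. We let $\eps\downarrow0$ and then $k\to\infty$, using \eqref{layer} and monotone convergence, and find
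\[
\int_DK*\beta_a=\int_DK*\beta_b'.
\]
By scaling, the two sides equal $c\,|D|\,a^{-s}$ and $c\,|D|\,b^{-s}$, with the same constant $c>0$, which is finite because $s<1$. Hence $a=b$.

Now let $f_1,f_2$ be two Scherk functions. Set $\varphi=\arctan(f_1-f_2)$ and
\[
\Psi_\eps(p,q):=\Phi_\eps\big(p,q,f_1(q)-f_1(p)\big)-\Phi_\eps\big(p,q,f_2(q)-f_2(p)\big).
\]
This function is antisymmetric, it has the same sign as $\varphi(q)-\varphi(p)$, and $|\Psi_\eps|\ge|\Psi_1|$ for $\eps\le1$. Subtract the two identities \eqref{flux}, multiply by $\varphi(p)$, and integrate over $D_k$. After symmetrizing and letting $\eps\downarrow0$, we obtain from \eqref{layer} that
\[
\int_{D_k}\int_{D_k}\Psi_1(p,q)\big(\varphi(q)-\varphi(p)\big)\,dq\,dp\le C_{a,b}\,k^{s-1}.
\]
The integrand is non-negative, and it is positive wherever $\varphi(p)\ne\varphi(q)$. Letting $k\to\infty$, we conclude that $\varphi$ is constant.
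\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:angle}]
In cylindrical coordinates $(r,\psi,z)$, we may assume that $X_\vartheta=\{0<\psi<\vartheta\}\cup\{\pi<\psi<\pi+\vartheta\}$. On each compact subset of $\R^3\setminus\partial X_\vartheta$, the functions $u_E(j\,\cdot)$ agree with $u_{X_\vartheta}$ for large $j$. Lemma~\ref{lem:stab}, applied to $\pm u_E(j\,\cdot)$ with $\eps_j=0$, gives $Au_{X_\vartheta}(e_1)=0$. The function $\vartheta\mapsto Au_{X_\vartheta}(e_1)$ is strictly increasing, and it vanishes at $\pi/2$ by symmetry (compare \cite[Theorem~3]{DdPW}). So $\vartheta=\pi/2$.
\end{proof}

\section{Remarks and open questions}

\begin{enumerate}[label=$\roman*)$,leftmargin=3em]
\item Our barriers depend on $s$, and we have not proved that the surfaces converge to their classical models as $s\uparrow1$. We also do not know whether the surfaces of Theorems~\ref{thm:single} and~\ref{thm:triple} are determined by the properties stated there.

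\item The construction uses the product structure of the box. It does not cover doubly periodic surfaces over a non-square rhombus, singly periodic surfaces with more than four wings, or the gyroid. The blow-down argument of Proposition~\ref{prop:angle} gives no obstruction over a rhombus, so oblique doubly periodic surfaces may exist although oblique singly periodic ones do not.
\end{enumerate}

\end{document}
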